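# Local laws, bulk universality and the Tracy–Widom law for random kernel matrices in every polynomial regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inner-product kernel matrix of $N\asymp d^\ell$ uniform points on a sphere in $\mathbb R^d$, for every $\ell>0$ and for general, possibly discontinuous, nonlinearities. Its global spectrum is known. We prove the optimal local law, eigenvalue rigidity and eigenvector delocalization. We also prove GOE statistics at every fixed bulk energy and Tracy–Widom statistics at every regular edge. The results include dense high-dimensional random geometric graphs. The proof does not use Hanson–Wright concentration, which fails for polynomial features.

## 1. Introduction

### 1.1 The model

Let $x_1,\dots,x_N$ be independent with the uniform law $\sigma$ on the sphere of radius $\sqrt d$ in $\mathbb R^d$. Assume $N/d^\ell\to\kappa\in(0,\infty)$ for a fixed real $\ell>0$. Fix a function $f$ that is $C^1$ outside a finite set, with $|f(t)|+|f'(t)|\le C(1+|t|)^C$. Jumps are allowed. Put
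$$K(x,y)=N^{-1/2}f(x\cdot y/\sqrt d),\qquad A_{ij}=K(x_i,x_j)\mathbf 1_{i\ne j}.$$
Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $A$, let $G(z)=(A-z)^{-1}$, and let $s(z)=N^{-1}\operatorname{Tr}G(z)$.

The matrix depends on only about $N^{1+1/\ell}$ random variables. We show that its local statistics are nevertheless those of the GOE.

### 1.2 Previous results

*Global law.* The limiting spectrum is a free convolution of a Marchenko–Pastur law and a semicircle law. This is due to Cheng–Singer [CS] and Do–Vu [DV] for $\ell=1$, and to Lu–Yau [LY] for integer $\ell$; see also [Mi]. Dubova, Lu, McKenna and Yau [DLMY] treat all $\ell$ and data with i.i.d. coordinates. Their error bound, at fixed $z$, is $d^{-1/2}$ at best.

*Extreme eigenvalues.* Convergence of the norm to the edge was proved, under conditions on $f$, by Fan–Montanari [FM] for $\ell=1$ and by Kogan–Nandy–Huang [KNH] for integer $\ell$ and Rademacher data. These results do not give fluctuations.

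*Local results.* For linear $f$ and $\ell=1$ the model is a correlation matrix, and edge universality is known [BPZ, PY]. For threshold $f$ and $d\gg N^3$, the graph is close in total variation to an Erdős–Rényi graph [BDER].

For Gram matrices of feature vectors $\phi$ of dimension $\asymp N$, optimal local laws [FMPW, MM] and the Tracy–Widom law [CL] were recently proved under the hypothesis that every quadratic form $\phi^TB\phi$ fluctuates by at most $N^{o(1)}\|B\|_F$. This hypothesis fails for polynomial features. If $\phi=x\otimes x$ and $B=B_1\otimes I$ with $B_1$ symmetric and traceless, the fluctuation has order $\sqrt d\,\|B\|_F$.

Outside these cases I know of no optimal local law or local universality theorem for $A$, even for $\ell=1$.

### 1.3 New results

Write $f=\sum_k a_kH_k$, where the $H_k$ are the orthonormal polynomials for the law of $x_1\cdot x_2/\sqrt d$. As $d\to\infty$, $H_k$ tends to the normalized Hermite polynomial and $a_k$ to the Hermite coefficient $c_k$. Let $\Pi_k$ be the projection onto spherical harmonics of degree $k$, of rank $n_k\sim d^k/k!$. As an operator on $L^2(\sigma)$,
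$$T:=NK=\sum_k t_k\Pi_k,\qquad t_k=a_k\sqrt{N/n_k}.$$
Define
$$r(b)=\sum_k\frac{a_k^2\,b}{1+t_kb},\qquad Z(b)=-\frac1b-r(b).$$
For $z\in\mathbb C^+$ the equation $Z(m)=z$ has a unique solution $m=m(z)\in\mathbb C^+$. It is the Stieltjes transform of a freely infinitely divisible probability measure $\mu_N$ [Ma]. The limit of $Z$ is the function appearing in [DLMY],
$$Z_\infty(b)=-\frac1b-\frac{\gamma_ab}{1+\gamma_bb}-\gamma_cb .$$
Here $\gamma_c=\sum_{k>\ell}c_k^2$, $\gamma_a=c_\ell^2$ and $\gamma_b=c_\ell\sqrt{\ell!\kappa}$, with $\gamma_a=\gamma_b=0$ if $\ell\notin\mathbb N$. We assume $\gamma_a+\gamma_c>0$.

A real number $E_0=Z_\infty(m_0)$ is called:

- a **bulk point** if $m_0\in\mathbb C^+$, that is, if the limiting density is positive and finite there;
- a **regular right edge** if $m_0\in\mathbb R\setminus\{0\}$, $Z_\infty'(m_0)=0<Z_\infty''(m_0)$, and $\liminf_N\inf_k|1+t_km_0|>0$.

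The last condition excludes an outlier that is exactly critical. Left edges are obtained from $f\mapsto-f$. At a regular right edge, $Z$ has a real critical point $m_*\to m_0$, and we set
$$E_*=Z(m_*),\qquad \vartheta=(Z''(m_*)/2)^{1/3}.$$

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-p})$ for every $p$. We write $X\prec Y$ if, for every $\delta>0$, $|X|\le N^\delta Y$ w.o.p.

**Theorem 1 (local law).** *Let $E_0$ be a bulk point or a regular right edge. There is $\delta_0>0$ such that, uniformly for $z=E+i\eta$ with $E\in I_0=[E_0-\delta_0,E_0+\delta_0]$ and $0<\eta\le\delta_0$,*
$$\max_{i,j}|G_{ij}-m\delta_{ij}|\prec\sqrt{\frac{\operatorname{Im}m}{N\eta}}+\frac1{N\eta},\qquad |s-m|\prec\frac1{N\eta}.$$
*Every interval $I\subset I_0$ contains $N\mu_N(I)+O_\prec(1)$ eigenvalues. Unit eigenvectors with eigenvalue in $I_0$ satisfy $\|v\|_\infty\prec N^{-1/2}$. In the edge case, for every $\delta>0$, w.o.p. there is no eigenvalue in $[E_*+N^{-2/3+\delta},E_0+\delta_0]$.*

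**Theorem 2 (bulk universality).** *Let $E=E_N$ converge to a bulk point. Then the points $N\operatorname{Im}m(E+i0)\,(\lambda_i-E)$ converge in distribution, in the vague topology, to the GOE bulk process $\mathrm{Sine}_1$ of intensity $1/\pi$.*

**Theorem 3 (edge universality).**

*(a) At a regular right edge, consider the points $N^{2/3}(\lambda_i-E_*)/\vartheta$ with $\lambda_i\le E_0+\delta_0$. For every $k$, the $k$ largest converge jointly in distribution to the $k$ largest points of the $\mathrm{Airy}_1$ point process.*

*(b) Assume*

> **(H)** *$\gamma_c>0$ or $\gamma_b>0$; and for each $k<\ell$, either $c_k\ne0$ or $t_k\to0$.*

*Then the top edge of the limiting law is regular. With $n_+=\sum_{k<\ell,\,c_k>0}n_k$,*
$$N^{2/3}(\lambda_{n_++1}-E_*)/\vartheta\ \Longrightarrow\ \mathrm{TW}_1 .$$

Condition (H) holds for ReLU and for the sign function, for every $\ell$.

For $f=\mathbf 1_{[\theta,\infty)}$, the matrix $\sqrt NA$ is the adjacency matrix of a random geometric graph. Theorem 2 applies for all $\theta$ and $\ell$. For each $\ell$, (H) holds for all but finitely many $\theta$, and it holds for all $\theta$ when $\ell\le2$. Thus $\lambda_2$ has Tracy–Widom fluctuations for $\ell\le1$, and $\lambda_{d+2}$ has them for $1<\ell\le2$.

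The data here are spherical, as in [LY]. This is the normalized model of [DLMY] with Gaussian coordinates. I do not treat general i.i.d. coordinates, cusps or hard edges.

### 1.4 Method

We add the points one at a time, and replace those not yet added by their mean-field effect. This interpolation was introduced for ridge regression by Cheng–Montanari [CM]. Under Hanson–Wright concentration it has been taken to scales $N^{-\delta}$ with $\delta<1/17$ [Ch]. It is a discrete form of the method of characteristics [HL, vSW].

Two further arguments remove the need for concentration of quadratic forms.

1. The pointwise square of the Schur complement kernel solves an operator Riccati equation whose noise is small in the Schatten 4-norm. This gives a spectral gap, which closes the local law at the optimal scale (Section 3).
2. The Stein kernel [NP] of the eigenfunctions, at a fixed point of the sphere, is a *deterministic quadratic observable* of them. An eigenstate thermalization bound in the sense of [CES] therefore shows that the eigenfunctions are Gaussian at a fresh point (Section 5).

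Gaussian integration by parts and exchangeability then give the microscopic loop equations. These characterize the limit by a theorem of Bourgade–Huang [BH]. Quantum ergodicity was also combined with [BH] in [GHW], for polynomials of Wigner matrices.

## 2. Preliminaries

A kernel $X$ is identified with its operator on $L^2(\sigma)$. We write $X_y=X(\cdot,y)$ and $\operatorname{dg}X(y)=X(y,y)$, and $X\circ Y$ is the pointwise product. The pairing $\langle\varphi,\chi\rangle=\int\varphi\chi\,d\sigma$ is bilinear, and $\langle\varphi\rangle=\int\varphi\,d\sigma$. We put $\Pi_\perp=1-\Pi_0$, $X^+=X$ and $X^-=\overline X$. Finally, $\varphi[u,v]=(\varphi(u)-\varphi(v))/(u-v)$.

Bounds for a fixed spectral parameter hold simultaneously for all parameters, by Lipschitz continuity and a union bound. We shrink $\delta_0$ when necessary.

Let $k_0=\lceil6\ell\rceil$. We may assume that $|a_{k_1}|\ge N^{-10}$ for some fixed $k_1>k_0$. If $f$ is not a.e. a polynomial, choose $k_1$ with $c_{k_1}\neq0$. Otherwise add $N^{-10}H_{k_1}$ to $f$, with $k_1>\deg f$. This changes $A$ by $O_\prec(N^{-9})$ in norm and $r$ by $O(N^{-20})$, so it affects neither the resolvent bounds nor the limit laws.

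### 2.1 Quoted results

**(T1)** [BH, Theorems 1.9 and 1.12, with $\beta=1$.] Let $\mathsf s(u)=C_N+\sum_{i\le N}(e_i-u)^{-1}$, with $C_N$ a real constant and $e_i$ random real points. Put $F=\prod_{j\le p}\mathsf s(v_j)$ and $F_j=\prod_{i\ne j}\mathsf s(v_i)$. Suppose that for each $p\ge0$, locally uniformly in $u,v_j\in\mathbb C\setminus\mathbb R$,
$$\mathbb E\Big[F\big(\mathsf s'(u)+\mathsf s(u)^2+\mathsf V(u)\big)+2\sum_jF_j\,\partial_{v_j}\mathsf s[u,v_j]\Big]\to0.\tag{2.1}$$
Then $\sum_i\delta_{e_i}$ converges in distribution, in the vague topology, to $\mathrm{Sine}_1$ if $\mathsf V=1$, and to $\mathrm{Airy}_1$ if $\mathsf V(u)=-u$.

**(T2)** [Pi, BCL.] A martingale in a Hilbert space, or in the Schatten class $S_4$, whose increments have norms at most $d_j$ is $O_\prec((\sum d_j^2)^{1/2})$. We also use Freedman's scalar inequality.

**(T3)** [Ol, Lemma 1, which is dimension-free.] Let $Y_1,\dots,Y_n$, with $n\le N$, be i.i.d. vectors of norm at most 1 in a real Hilbert space, and let $\Sigma=n\,\mathbb E\,Y_1\otimes Y_1$. Then $\|\sum_j Y_j\otimes Y_j-\Sigma\|\prec1+\|\Sigma\|^{1/2}$.

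**(T4)** Polynomials of degree at most $k$ on the sphere satisfy $\|\varphi\|_p\le C_{k,p}\|\varphi\|_2$ [Be]. Let $\mathcal L=-\Delta$ and $P_t=e^{-t\mathcal L}$. The Ricci curvature is at least $1/2$, so $|\nabla P_t\varphi|\le e^{-t/2}P_t|\nabla\varphi|$ and $|\nabla P_t\varphi|^2\le t^{-1}P_t|\varphi|^2$ [BGL].

### 2.2 The deterministic equation

For $z=E+i\eta$, put $\rho=\operatorname{Im}m(z)$ and $\mathfrak d=|Z'(m(z))|$. Also put $h_b=(1+bT)^{-1}$. We use three regions.

- **(B)** and **(E)**: $|E-E_0|\le2\delta_0$ and $\eta\le2\delta_0$, where $E_0$ is a bulk point, respectively a regular right edge.
- **(O)**: under (H), with $E_0$ the top edge, $E_0+\delta_0\le E\le N^{o(1)}$ and $\eta\le N^{-1/4}$.

Let $\mathbf D_\tau$ be the part of these regions where $N\eta\rho\ge N^\tau$.

In (B) and (E), $|1+t_kb|\ge c$ for $b$ near $m_0$, and hence $|t_k/(1+t_kb)|\le C$. The terms of $r$ with $k<\ell$ are therefore $O(\sqrt{n_k/N})$, and $Z\to Z_\infty$ uniformly near $m_0$.

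In (B), let $\pi_0=\gamma_a\delta_{\gamma_b}+\gamma_c\delta_0$. The condition $\operatorname{Im}Z_\infty(m_0)=0$ says that $\int|m_0/(1+tm_0)|^2d\pi_0=1$. Since $m_0/(1+tm_0)$ is never real,
$$m_0^2Z_\infty'(m_0)=1-\int\Big(\frac{m_0}{1+tm_0}\Big)^2d\pi_0\ne0 .$$
So $m$ extends analytically across $I_0$, and $\rho\asymp\mathfrak d\asymp1$.

In (E), local inversion gives $m-m_*\sim\vartheta^{-3/2}\sqrt{z-E_*}$, with a real power series in the square root. Hence $\mathfrak d\asymp|z-E_*|^{1/2}$. Moreover $\rho\asymp\mathfrak d$ for $E\le E_*$, and $\rho\asymp\eta/\mathfrak d$ for $E>E_*$.

For (O), use the variable $\phi=-1/b$. Then $Z=\phi+\sum_k a_k^2/(\phi-t_k)$ and $Z_\infty=\phi+\int(\phi-t)^{-1}d\pi_0$. To the right of $\operatorname{supp}\pi_0$, the function $Z_\infty$ is strictly convex. Its minimum, attained at some $\phi_0$, is the top edge.

Under (H) we have $\phi_0>0$, and each $t_k$ tends to $0$, tends to $\gamma_b$, or diverges polynomially. So the top edge is regular. For $\phi_0+c\le\phi\le N^{o(1)}$ we also have $|\phi-t_k|\ge c'$ and $dZ/d\phi\asymp1$. Thus $m$ is real analytic on $(E_*,N^{o(1)}]$, and in (O) we have $\mathfrak d=N^{o(1)}$ and $\rho=\eta N^{o(1)}$.

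In all three regions there is therefore a radius $\varsigma=N^{-o(1)}\le|m|/4$ such that
$$|m|\le C,\qquad |z|+|m|^{-1}+\sup_{|b-m|\le2\varsigma}(\|h_b\|+\|Th_b\|)\prec1,\qquad \eta\prec\rho\prec\mathfrak d\prec1.\tag{2.2}$$
In (B) and (E), $\varsigma$ and these bounds are constants.

### 2.3 Moments of linear forms

Call points *separated* if $|y_i\cdot y_j|\le d^{2/3}$ for $i\ne j$. Polynomially many independent points are separated with probability at least $1-e^{-cd^{1/3}}$.

**Lemma 4.** *Let $y_1,\dots,y_n$ be separated, with $n\le N+1$. For $u\in\mathbb C^n$ and $\chi\in L^2$, the function $\varphi=\sum_ju_jK_{y_j}+T\chi$ satisfies*
$$\|\varphi\|_p\le C_p(\|\varphi\|_2+\|\chi\|_2).$$
*The Gram matrix of the functions $H_{k_1}(x\cdot y_j/\sqrt d)$ is $I+O(1/N)$ in norm.*

*Proof.* We start with a spherical version of a Gaussian estimate of Taqqu [Ta]. Fix $q$ separated points and put $X_a=x\cdot y_a/\sqrt d$. Let $\phi_1,\dots,\phi_q$ have uniformly polynomial growth, and let $j$ of them be orthogonal to $H_0,\dots,H_{k_0}$. We claim that
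$$\Big|\int\prod_a\phi_a(X_a)\,d\sigma(x)\Big|\le Cd^{-jk_0/6}.\tag{2.3}$$

The density of $X$ is $C_{d,q}(\det\Gamma)^{-1/2}(1-X^T\Gamma^{-1}X/d)_+^{(d-q-2)/2}$, where $C_{d,q}\asymp1$ and $\Gamma=I+O(d^{-1/3})$. Its ratio to the product of its marginals is holomorphic on the polydisc $|X_a|\le d^{1/6}$. The ratio is bounded there, since its logarithm is $O(1+d^{-1/3}|X|^2+|X|^4/d)$.

Expand the ratio in a Taylor series. A monomial of degree less than $jk_0$ has degree less than $k_0$ in one of the $j$ distinguished variables, so it integrates to zero. On the half polydisc the remainder is $O((|X|d^{-1/6})^{jk_0})$. The complement has mass at most $e^{-cd^{1/3}}$ under both laws. This proves (2.3). The case $q=j=2$ gives the Gram matrix claim.

If $f$ is a polynomial, the norm bound is (T4). Otherwise let $f_>=\sum_{k>k_0}a_kH_k$, so that $\|f_>\|_2\ge c$, and let $\Sigma(x)=\sum_j u_jf_>(x\cdot y_j/\sqrt d)$.

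Expand $\|\Sigma\|_p^p$ for even $p$, and group equal indices. An index occurring $l\ge2$ times contributes at most $C\|u\|_2^l$. By (2.3), an index occurring once contributes at most $C\sqrt n\,d^{-k_0/6}\|u\|_2$. Hence $\|\Sigma\|_p\le C\|u\|_2$. The case $q=2$ of (2.3) gives $\|\Sigma\|_2\ge c\|u\|_2$.

Let $T_>$ be the part of $T$ of degree above $k_0$. Integrating (2.3), with $j=q=p$, against $\prod_a|\chi(y_a)|$ gives $\|T_>\chi\|_p\le C\|\chi\|_2$. Here the nonseparated tuples are handled by Cauchy–Schwarz.

These bounds control the part $N^{-1/2}\Sigma+T_>\chi$ of $\varphi$. The rest has degree at most $k_0$, and (T4) applies. ∎

### 2.4 Schur complement kernels

Let $A_n$ be the upper-left $n\times n$ minor of $A$. For $z\in\mathbb C^+$ put
$$R_n^0(x,y)=\sum_{i,j\le n}K(x,x_i)(A_n-z)^{-1}_{ij}K(x_j,y),\qquad S_n^0=K-R_n^0 .$$
As an operator, $\operatorname{Im}R_n^0\ge0$. For $b\in\mathbb C^+$ we may therefore define $S_n^b=S_n^0(1+NbS_n^0)^{-1}$, with kernel
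$$S_n^b(x,y)=S^0_n(x,y)-\big\langle S^0_{n,x},\big(S_n^0+(Nb)^{-1}\big)^{-1}S^0_{n,y}\big\rangle .$$
Put $R_n^b=K-S_n^b$ and $g_n^b(y)=-1/(z+R_n^b(y,y))$.

The kernel $S_n^b$ is a Schur complement with respect to an operator on $\mathbb C^n\oplus L^2$. That operator has diagonal blocks $A_n-z$ and $K+(Nb)^{-1}$, and off-diagonal block $K(x_i,\cdot)$. Blocks may be eliminated in any order, so
$$S_{n+1}^b=S_n^b-g_n^b(x)\,S^b_{n,x}\otimes S^b_{n,x},\qquad x=x_{n+1}.\tag{2.4}$$

Let $\varphi$ be an $L^2$ function or a point mass, and put $\varphi'=\varphi-NbS^b\varphi$. Then $S^b\varphi=S^0\varphi'$, which gives the Ward identity
$$\operatorname{Im}\langle\bar\varphi,R^b\varphi\rangle=\operatorname{Im}\langle\bar\varphi',R^0\varphi'\rangle+N\operatorname{Im}b\,\|S^b\varphi\|_2^2.\tag{2.5}$$
In particular, for $S=S_n^b$ and $R=R_n^b$,
$$S^*S,\ SS^*\le\frac{\operatorname{Im}R}{N\operatorname{Im}b},\qquad\|S_y\|_2^2\le\frac{\operatorname{Im}R(y,y)}{N\operatorname{Im}b},\qquad\|S\|\le\frac1{N\operatorname{Im}b}.\tag{2.6}$$

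The function $S_y$ has the form $K_y-\sum_j u_jK_{x_j}-bTS_y$. If $|b|\le C$ and $y,x_1,\dots,x_n$ are separated, Lemma 4 gives
$$\|S_y\|_p\le C_p\|S_y\|_2.\tag{2.7}$$

**Lemma 5.** *Let $N-2\le n\le N$. Simultaneously for $|z|\le N^{o(1)}$ and $0<\eta\le1$, we have $\|S_n^0(z)\|\prec1/(N\eta)$. Under (H), for each $\delta>0$, w.o.p. $\lambda_{n_++1}\le N^\delta$, while the first $n_+$ eigenvalues exceed $N^c$.*

*Proof.* Split $T=T_1+T_2$, where $T_1$ contains the eigenvalues with $|t_k|>N^\delta$. Its rank is $O(N^{1-2\delta})$, and it involves only degrees $k<\ell$.

Define $U\varphi=N^{-1/2}(\varphi(x_i))_i$ on the range of $T_1$, and define $U_2\varphi=N^{-1/2}(T_2\varphi(x_i))_i$. By (T3), w.o.p. $\frac12\le U^*U\le2$, and $\|U_2\|\prec N^\delta$. We have $A_n=UT_1U^*+A'$, where $A'$ is the zero-diagonal matrix of the kernel $T_2/N$, minus the scalar $N^{-1}\operatorname{Tr}T_1=O(1)$.

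We bound $A'$ by decoupling, as in [KRM]. Fix disjoint index sets $I,I'$ and condition on $(x_i)_{i\in I}$. The columns of the block $A'_{II'}$ are i.i.d., have norm $O_\prec(1)$, and have second moment of norm at most $\|U_2\|^2/N$. After truncation, (T3) gives $\|A'_{II'}\|\prec N^\delta$. Dyadic splitting writes the off-diagonal part of $A'$ as $O(\log N)$ direct sums of such blocks. Hence $\|A'\|\prec N^\delta$. Weyl's inequalities give the last assertion.

Let $\|\varphi\|_2=1$, $u=(A_n-z)^{-1}(UT_1+U_2)\varphi$ and $\chi=NS_n^0\varphi$. Then $\chi=\chi_1+\chi_2$, where $\chi_1=T_1(\varphi-U^*u)$ and $\chi_2=T_2\varphi-U_2^*u$. The equation for $u$ reads
$$U\chi_1=(A'-z)u-U_2\varphi .$$
Thus $\|\chi\|_2\prec N^\delta(1+\|u\|)$. Also $\eta\|u\|^2=-\operatorname{Im}\langle\bar\varphi,\chi\rangle\le\|\chi\|_2$. Therefore $\|\chi\|_2\prec N^{2\delta}/\eta$, and $\delta$ is arbitrary. ∎

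## 3. The flow

Fix $\zeta\in\mathbf D_\tau$, and put $\eta=\operatorname{Im}\zeta$, $m=m(\zeta)$ and $\rho=\operatorname{Im}m$. Fix $M\in\{N-2,N-1\}$. Take $w\in i\mathbb R_+$ with $N^{-\tau/2}\eta\le|w|\le N^{-\delta}\eta$ for some fixed $\delta>0$. Set
$$z_w=\zeta+r(m)-r(m+w)=\zeta+O_\prec(|w|),\qquad b_n=w+(M-n)m/N .$$
For $0\le n\le M$, let $S_n,R_n,g_n$ denote the objects of §2.4 with $z=z_w$ and $b=b_n$. Define
$$\Psi_n=\Big(\frac{\rho}{N\operatorname{Im}b_n}\Big)^{1/2},\qquad\varepsilon_n=\frac{\Psi_n}\rho,\qquad\mathfrak g_n=\varepsilon_n^{1/2}+d^{-1/2}.$$
Then $\Psi_n^{-2}=\Psi_M^{-2}+M-n$ and $\Psi_0^{-2}\sim N$. Also $\Psi_n\le C\varepsilon_n$ and $\varepsilon_n\le N^{-\tau/4}$.

We use $\sum_{j\le n}\Psi_j^{2+a}\le C_a\Psi_n^a$ for $a>0$, and $\sum_j\Psi_j^2\le C\log N$. The product $\prod_i(1+\Psi_i^2)$ telescopes, so Gronwall's inequality takes the following form. If $u_n\ge0$ and $e_n$ is nondecreasing, then
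$$u_n\le e_n\Psi_n^2+\sum_{j<n}\Big((1+N^{-c})\Psi_j^2+\frac CN\Big)u_j\quad\Longrightarrow\quad u_n\le Ce_n\Psi_n^2\log N.\tag{3.1}$$

Let $Q_n^\pm=S_n^\pm\circ S_n$.

**Proposition 6.** *The following hold uniformly in $n\le M$.*

*(a) For fresh independent points $y,y'$, we have $|g_n(y)-m|+\|S_{n,y}\|_2+|S_n(y,y')|\prec\Psi_n$.*

*(b) W.o.p. $|m|^2\|Q_n^\pm\|\le(1+N^{-c})\Psi_n^2$. Moreover $\|Q_n^\pm\Pi_\perp\|\prec\mathfrak g_n\Psi_n^2$.*

*(c) In region (B), w.o.p. $|\langle Q_n^+1\rangle|\le C/N+\varepsilon_n^{1/3}\Psi_n^2$.*

*(d) For $h=1$, and for $h=h_b$ with $|b-m|\le2\varsigma$, we have $\|\Pi_\perp\operatorname{dg}(hR_n)\|_2\prec\Psi_n$.*

*Proof.* Put $\Theta_n=1/m-1/g_n=1/m+z_w+\operatorname{dg}R_n$. Since $\operatorname{dg}R_0=r(b_0)$, the function $\Theta_0=r(b_0)-r(m+w)$ is a constant of size $O_\prec(1/N)$.

**Step 0: stopping.** Let $\Lambda=\mathfrak g_M^{-1/2}\ge N^c$. Then $\Lambda^2\varepsilon_n\le\varepsilon_n^{1/2}$ and $\Lambda\mathfrak g_n\le1$.

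Call $y$ *typical at time $n$* if $y,x_1,\dots,x_n$ are separated and $|\Theta_j(y)|\le\Lambda\Psi_j$ for all $j\le n$. Fix a large $p$. Stop at the first $n$ at which either the atypical set has measure above $N^{-p}$, or $x_{n+1}$ is atypical. Steps 1–4 estimate the process up to and including this time.

All kernels are pointwise bounded by $N^C$. A set of measure $O(N^{-p})$ therefore contributes at most $N^{C-p/4}$ to each integral, norm or conditional expectation below, and we discard such sets. In particular, we restrict martingale increments to typical $x_{n+1}$. In multiplication operators we replace $g_n$ by $m$ at atypical points.

Drop the index $n$. For typical $y$ we have $\operatorname{Im}R(y,y)\le\rho|m|^{-2}+\Lambda\Psi$. By (2.6) and (2.7),
$$|m|^2\|S_y\|_2^2\le(1+N^{-c})\Psi^2,\qquad|S_y|\prec\Psi,\qquad\|S\|_{HS}\prec\Psi,\qquad\|S\|\le\varepsilon\Psi.\tag{3.2}$$
The pointwise bound holds off a discarded set. The Schur test gives the first part of (b). By Cauchy–Schwarz,
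$$\|\operatorname{dg}(XS)\|_2\prec\Psi\|X\|_{HS}\quad\text{for every }X.\tag{3.3}$$

**Step 1: one increment.** Lowering $b$ by $m/N$ replaces $S$ by
$$\tilde S=S(1-mS)^{-1}=S+SYS,\qquad Y=m(1-mS)^{-1}.$$
It replaces $g$ by $\tilde g=g+O_\prec(\Psi^2)$. Let $x=x_{n+1}$, and let $\mathbb E_x$ denote the expectation over $x$. By (2.4),
$$D:=S_{n+1}-S_n=-\tilde g(x)\,\tilde S_x\otimes\tilde S_x+SYS,\qquad\mathbb E_xD=-S\Xi S,\tag{3.4}$$
where $\Xi=(1+YS)\tilde g(1+SY)-Y$. In operator norm,
$$\Xi=(g-m)+O_\prec(\varepsilon\Psi)=m^2\Theta+O_\prec(\Lambda^2\varepsilon\Psi),\qquad\|\Xi\|\prec\Lambda\Psi .\tag{3.5}$$
The kernel $SYS$ is pointwise $O_\prec(\Psi^2)$ and has Hilbert–Schmidt norm $O_\prec(\varepsilon\Psi^2)$.

**Step 2: the Riccati equation.** The increment of $Q=Q^\pm$ is $S^\pm\circ D+D^\pm\circ S+D^\pm\circ D$.

The first two terms have conditional mean of Hilbert–Schmidt norm $\prec\Psi\|S\Xi S\|_{HS}\prec\Lambda\varepsilon\Psi^4$. In the third term, the product of the two rank-one parts has conditional mean $\tilde Q\,\tilde g^\pm\tilde g\,\tilde Q$, where $\tilde Q=\tilde S^\pm\circ\tilde S$. This equals $m^\pm mQ^2+O_\prec(\Lambda\Psi^5)$. The other products contain $SYS$ and are $O_\prec(\varepsilon\Psi^4)$.

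For the martingale part, observe that $S^\pm\circ(\tilde S_x\otimes\tilde S_x)$ is the operator $S^\pm$ multiplied on both sides by the function $\tilde S_x$. Its $S_4$ norm is therefore
$$\prec\Psi^2\|S\|^{1/2}\|S\|_{HS}^{1/2}\prec\varepsilon^{1/2}\Psi^3 .$$
Also $\|D^\pm\circ D\|_{HS}\prec\Psi^4$. Summing and using (T2), we obtain in operator norm
$$Q_n=Q_0+m^\pm m\sum_{j<n}Q_j^2+O_\prec(\varepsilon_n^{1/2}\Psi_n^2).\tag{3.6}$$

The kernel $Q_0$ is rotation invariant, so its eigenvalues on the range of $\Pi_\perp$ have multiplicity at least $d$. Hence
$$\|Q_0\Pi_\perp\|\le d^{-1/2}\|Q_0\|_{HS}\prec d^{-1/2}\Psi_0^2 .$$
Multiply (3.6) on the right by $\Pi_\perp$ and apply (3.1). This proves (b).

**Step 3: the function $V=Q^+1$.** On the constant function, the martingale increments of Step 2 are smaller. Indeed,
$$\big(S\circ(\tilde S_x\otimes\tilde S_x)\big)1=\tilde S_x\cdot S\tilde S_x$$
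has $L^2$ norm $\prec\varepsilon\Psi^3$. Thus, in $L^2$,
$$V_n=V_0+m^2\sum_{j<n}Q_j^+V_j+O_\prec(\Lambda\varepsilon_n\Psi_n^2).$$
The function $V_0$ is constant, and $\Pi_\perp Q^+V=(\langle V\rangle+\Pi_\perp Q^+\Pi_\perp)\Pi_\perp V$. By (b) and (3.1),
$$\|\Pi_\perp V_n\|_2\prec\Lambda\varepsilon_n\Psi_n^2.\tag{3.7}$$

**Step 4: closing the bootstrap.** The increment of $\Theta(y)$ is $-D(y,y)=O_\prec(\Psi^2)$. By (3.5), its conditional mean is
$$\langle S_y,\Xi S_y\rangle=m^2(Q^+\Theta)(y)+O_\prec(\Lambda^2\varepsilon\Psi^3).\tag{3.8}$$

First take the average in $y$. By (3.7), the drift of $\langle\Theta\rangle$ is $m^2\langle V\rangle\langle\Theta\rangle+O_\prec(\Lambda^2\varepsilon\Psi^3)$. The random part of its increment is
$$\tilde g(x)\langle\tilde S_x,\tilde S_x\rangle=mV(x)+O_\prec(\Lambda\Psi^3).$$
By (3.7), its conditional standard deviation is $\prec\Lambda\varepsilon\Psi^2$. Since $\varepsilon\Psi=\Psi^2/\rho$, Freedman's inequality and (3.1) give
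$$|\langle\Theta_n\rangle|\prec\Lambda^2\varepsilon_n\Psi_n\le\Psi_n .$$

Next, (b) gives
$$\|Q^+\Theta\|_2\le\|Q^+\|\,|\langle\Theta\rangle|+\|Q^+\Pi_\perp\|\,\|\Theta\|_2\prec\Psi^3 .$$
Summing (3.8) and using (T2) in $L^2$, we get $\|\Theta_n\|_2\prec\Psi_n$.

Finally fix $y$. While $y$ is typical, $|(Q^+\Theta)(y)|\le\|S_y\|_4^2\|\Theta\|_2\prec\Psi^3$. So $|\Theta_n(y)|\prec\Psi_n$, up to and including the first time at which $y$ is atypical. Since $\Lambda\ge N^c$, each fixed $y$ remains typical w.o.p.

By Fubini and Markov's inequality, w.o.p. the atypical set has measure at most $N^{-p}$ at all times up to the stopping time. The probability of stopping is therefore $O(N^{1-p})$. Since $p$ is arbitrary, (a) and (b) hold without stopping, and $\|\Xi\|\prec\Psi$.

**Step 5: parts (c) and (d).** Let $v_n=m^2\langle V_n\rangle$. By (3.6) and (3.7),
$$v_n=v_0+\sum_{j<n}v_j^2+O_\prec(\varepsilon_n^{1/2}\Psi_n^2).$$
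We have $Nv_0=m^2r'(b_0)$ and $N|v_0|\le1+o(1)$. In (B) we also have $|1-Nv_0|=|m^2Z'(m)|+o(1)\ge c$. Hence $|1-nv_0|\ge c'$ for all $n\le N$.

The sequence $v_0/(1-nv_0)$ is $O(1/N)$, and it solves the noiseless recursion up to $O(N^{-2})$. Apply (3.1) to its difference from $v_n$. This gives (c).

For (d), the function $\operatorname{dg}(hR_0)$ is constant. The increment has conditional mean $\operatorname{dg}(hS\Xi S)$, of $L^2$ norm $\prec\Psi^3$ by (3.3). Its random part is $\tilde g(x)\,\tilde S_x\cdot h\tilde S_x$, of $L^2$ norm $\prec\Psi^2$. Sum and use (T2). ∎

## 4. Proof of Theorem 1

### 4.1 Removing the regularization

Let $\Psi=(\rho/(N\eta))^{1/2}$, and fix $0<\delta\le\tau/4$. By Lemma 5, w.o.p. the kernel $S_M^w(z_w)$ is analytic and polynomially bounded on the complex disc $|w|\le N^{-\delta}\eta$.

For any function $\Phi$ with these two properties, Cauchy's estimate for the $p$-th finite difference gives
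$$\Phi(0)=\sum_{j=1}^p(-1)^{j+1}\binom pj\Phi(ijN^{-2\delta}\eta)+O(N^{C-p\delta}).$$
Proposition 6 applies at the points on the right, with $\Psi_M\le N^\delta\Psi$. Take for $\Phi$ the quantities $\Theta_M(y)$, $S_M(y,y')$, $S_{M,y}$ and $\Pi_\perp\operatorname{dg}(hR_M)$. Since $\delta$ and $p$ are arbitrary, parts (a) and (d) hold at $w=0$, with bound $\Psi$.

In the rest of this section and in Sections 6 and 7, we use
$$x=x_N,\qquad R=R^0_{N-1}(z),\qquad S=K-R,\qquad g=G_{NN}=g^0_{N-1}(x),\qquad \theta_h=\Pi_\perp\operatorname{dg}(hR).$$
Put $\theta^*=\sup_{|b-m|\le\varsigma}|\theta_{h_b}|$. Using Cauchy's formula in $b$, we have shown that on $\mathbf D_\tau$
$$|g-m|+\|S_x\|_2+\|\theta^*\|_2\prec\Psi.\tag{4.1}$$
Also
$$G_{N,N-1}=-g\,g^0_{N-2}(x_{N-1})\,S^0_{N-2}(x_N,x_{N-1})\prec\Psi .$$
Exchangeability gives the entrywise law on $\mathbf D_\tau$.

### 4.2 An exact identity and the averaged law

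Let $R^{(j)},S^{(j)}$ be the kernels with $x_j$ removed, and let $h=h_s$. The Schur formula gives
$$R_N^0=\sum_jG_{jj}\,K_{x_j}\otimes S^{(j)}_{x_j}.$$
Since $sNKh=1-h$ and $sN\operatorname{dg}(hK^2)=r(s)$, it follows that
$$s\operatorname{Tr}(hR_N^0)=\frac1N\sum_jG_{jj}\Big[r(s)-R^{(j)}(x_j,x_j)+(hR^{(j)})(x_j,x_j)\Big].$$

Now use $-G_{jj}R^{(j)}(x_j,x_j)=1+zG_{jj}$ and $R_N^0=R+gS_x\otimes S_x$. Put
$$\mathcal P(s)=1+zs+sr(s)=s(z-Z(s)).$$
For every bounded symmetric function $F$ of the points, exchangeability gives
$$\mathbb E[F\mathcal P(s)]=-\mathbb E[Fg\,\theta_{h_s}(x)]+\mathbb E[Fg^2\langle S_x,h_sS_x\rangle].\tag{4.2}$$

We also have
$$\operatorname{Tr}G=\operatorname{Tr}(A_{N-1}-z)^{-1}+\partial_z\log g.\tag{4.3}$$
By (4.1) and Cauchy's estimate, $\partial_z\log(g/m)\prec\Psi/\eta$. Hence $s=s_0+O_\prec(\Psi/(N\eta))$, where $s_0$ is independent of $x$. Since $|s-m|\prec\Psi\prec N^{-\tau/2}\mathfrak d$, Taylor expansion gives
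$$|\mathcal P(s)-\mathcal P(s_0)|\prec e:=\frac{\mathfrak d\Psi}{N\eta},\qquad\mathfrak d\,|s-m|\prec|\mathcal P(s)| .$$

Take $F=\mathcal P^{p-1}\overline{\mathcal P}^p$ in (4.2). From the first expectation on the right, subtract $F(s_0)\,m\,\theta_{h_{s_0}}(x)$, which has conditional mean zero. By (4.1),
$$\mathbb E|\mathcal P|^{2p}\prec\Psi^2\,\mathbb E(|\mathcal P|+e)^{2p-1}+\Psi e\,\mathbb E(|\mathcal P|+e)^{2p-2}.$$
Young's inequality gives $\mathcal P\prec\Psi^2+e+\sqrt{\Psi e}$. Dividing by $\mathfrak d$ and using (2.2),
$$|s-m|\prec\frac1{N\eta}\sqrt{\frac\rho{\mathfrak d}}\qquad\text{on }\mathbf D_\tau.\tag{4.4}$$

### 4.3 Consequences

Below $\mathbf D_\tau$, the monotonicity of $\eta\operatorname{Im}G_{ii}$ and of $\eta\operatorname{Im}m$ gives
$$|\partial_\eta G_{ij}|+|\partial_\eta m|\prec N^\tau/(N\eta^2).$$
Integrate downward from the boundary of $\mathbf D_\tau$. As $\tau$ is arbitrary, both local laws hold for all $0<\eta\le\delta_0$.

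The counting estimate follows by the standard Helffer–Sjöstrand argument [BK]. Delocalization follows from $|v(i)|^2\le\eta\operatorname{Im}G_{ii}(\lambda+i\eta)$ with $\eta=1/N$.

It remains to exclude outliers. Let $E\ge E_*+N^{-2/3+\delta}$ lie in (E) or (O), with $\delta$ small. Put $\varkappa=\min(E-E_*,1)$ and $\eta=N^{-1/2+\delta/4}\varkappa^{1/4}$. Then
$$N\eta\rho=N^{\delta/2+o(1)},\qquad\rho/\mathfrak d\prec\eta/\varkappa\le N^{-\delta/2}.$$
Consider
$$\operatorname{Im}s(E+i\eta)-\tfrac12\operatorname{Im}s(E+2i\eta)=\frac1N\sum_i\frac{3\eta^3}{((\lambda_i-E)^2+\eta^2)((\lambda_i-E)^2+4\eta^2)}.$$
The same expression for $m$ is $O(\rho\eta^2/\varkappa^2)=o(1/(N\eta))$. By (4.4), the displayed quantity is $o(1/(N\eta))$ w.o.p., simultaneously in $E$. An eigenvalue at $E$ would contribute $3/(4N\eta)$, so there is none. This proves Theorem 1. ∎

Under (H), Lemma 5 gives a deterministic sequence $N^{o(1)}$ that exceeds $\lambda_{n_++1}$ with probability tending to one. Region (O) contains no eigenvalue. So with probability tending to one, $\lambda_{n_++1}$ is the largest eigenvalue below $E_0+\delta_0$. Thus Theorem 3(b) follows from Theorem 3(a).

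## 5. Eigenfunctions are Gaussian at a fresh point

### 5.1 Quadratic observables along the flow

Consider the flow in region (B) or (E). Let $B$ be a deterministic real bounded operator, not necessarily symmetric, such that
$$|\langle\varphi,B\chi\rangle|\le N^C\|\varphi\|_\infty\|\chi\|_\infty.\tag{5.1}$$
Put $J_n=\operatorname{Im}R_n/\rho\ge0$ and $W_n^\pm(y)=\langle S_{n,y}^\pm,BS_{n,y}\rangle$. Define
$$\mathsf q_n^2=\mathbb E\operatorname{Tr}(J_nBJ_nB^T),\qquad\mathsf w_n=\Psi_n^{-2}\max_\pm\big(\mathbb E\|W_n^\pm\|_2^2\big)^{1/2}.$$
Let $\mathsf b=N|\langle W_0^-\rangle|$ in (B), and $\mathsf b=N\max_\pm|\langle W_0^\pm\rangle|$ in (E).

**Proposition 7.** $\ \mathsf q_M\prec\mathsf q_0+\mathsf b+\mathfrak g_0\mathsf w_0+N^{-1}$.

*Proof.* Every operator paired with $B$ below is a mixture, of polynomially bounded mass, of operators $\varphi\otimes\chi$ with $\|\varphi\|_\infty,\|\chi\|_\infty\le1$. For $J_n$ this follows from (2.5). By (5.1) and Proposition 6, exceptional sets and events contribute $O(N^{-p})$ for every $p$. We omit these contributions.

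By (2.6), $S^*S$ and $SS^*$ are at most $\Psi^2J$. So, for all choices of signs,
$$\mathbb E\|S^\pm BS^\pm\|_{HS}^2\le\Psi^4\mathsf q^2.\tag{5.2}$$
The same holds, up to a constant, with $\tilde S$ in either position. Define $\tilde W$ as $W$, with $\tilde S$ in place of $S$. By (3.3), $\tilde W-W$ has mean-square size $\prec\Psi^3\mathsf q$.

*The recursion for $\mathsf q$.* The increment of $J$ is $\Delta J=-\operatorname{Im}D/\rho$. By (3.4),
$$\pm\mathbb E_x\Delta J\le\rho^{-1}\|\Xi\|\Psi^2J=O_\prec(\varepsilon\Psi^2)J .$$
So the terms linear in $\Delta J$ contribute $O_\prec(\varepsilon\Psi^2)\mathsf q^2$.

In $\operatorname{Tr}(\Delta J\,B\,\Delta J\,B^T)$, the products of two rank-one parts are bounded by $C\rho^{-2}|\tilde W^\pm(x)|^2$. After applying $\mathbb E_x$, every other term is $\rho^{-2}$ times a trace containing two factors as in (5.2) and otherwise bounded operators. Since $\rho^{-2}\Psi^4=\varepsilon^2\Psi^2$,
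$$\mathsf q_{n+1}^2\le\big(1+O_\prec(\varepsilon_n\Psi_n^2)\big)\mathsf q_n^2+O_\prec(\varepsilon_n^2\Psi_n^2)\,\mathsf w_n^2 .$$
As $\sum_n\varepsilon_n\Psi_n^2\le CN^{-\tau/4}$, we conclude that
$$\max_n\mathsf q_n\prec\mathsf q_0+\max_n\varepsilon_n\mathsf w_n.\tag{5.3}$$

*The recursion for $W$.* Sizes here are root mean squares over $y$ and all the points. The increment of $W^\pm(y)$ is
$$\langle D_y^\pm,BS_y\rangle+\langle S_y^\pm,BD_y\rangle+\langle D_y^\pm,BD_y\rangle .$$

The first term has random part $-\tilde g^\pm(x)\tilde S^\pm(x,y)(\tilde S^\pm BS)(x,y)$, of size $\prec\Psi^3\mathsf q$. Its conditional mean is $-\operatorname{dg}(S^\pm\Xi^\pm S^\pm BS)$, of size $\prec\Psi^4\mathsf q$ by (3.3). The second term is treated in the same way. The third equals
$$\tilde g^\pm(x)\tilde g(x)\tilde Q^\pm(y,x)\tilde W^\pm(x)+O_\prec(\Psi^4\mathsf q)=m^\pm m\,Q^\pm(y,x)W^\pm(x)+O_\prec(\Psi^4\mathsf q+\Psi^5\mathsf w),$$
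and its main term has size $\prec\Psi^4\mathsf w$.

Let $\mathsf M=\max_n(\mathsf q_n+\mathfrak g_n\mathsf w_n)$. The kernels $Q^\pm$ are symmetric, so Proposition 6(b) gives $\|Q^\pm-\langle Q^\pm1\rangle\Pi_0\|\prec\mathfrak g\Psi^2$. Summing, and using the orthogonality of martingale increments,
$$W_n^\pm=W_0^\pm+m^\pm m\sum_{j<n}\langle Q_j^\pm1\rangle\langle W_j^\pm\rangle+O_\prec(\Psi_n^2\mathsf M).$$

The sum is constant in $y$, so this formula bounds $\Pi_\perp W_n^\pm$ directly. For the mean, (3.1) gives size $\prec\Psi_n^2(N|\langle W_0^\pm\rangle|+\mathsf M)$. For the sign $+$ in region (B), the coefficients have bounded sum by Proposition 6(c). In that case we get the better bound $|\langle W_0^+\rangle|+\Psi_n^2\mathsf M$. Altogether,
$$\mathsf w_n\prec\mathsf M+\mathsf b+\mathsf w_0\Psi_0^2/\Psi_n^2 .$$

The ratio $\mathfrak g_n/\Psi_n^2$ decreases in $n$. Together with (5.3), this gives
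$$\mathsf M\prec\mathsf q_0+\mathfrak g_M(\mathsf M+\mathsf b)+\mathfrak g_0\mathsf w_0 .$$
Since $\mathfrak g_M\le N^{-c}$, the claim follows. ∎

### 5.2 An approximate Stein identity

Let $E$ be the energy in Theorem 2, or let $E=E_*$. Put $\eta_E=N^{-1}$ or $N^{-2/3}$ respectively, and $m_E=m(E+i0)$.

Let $(\lambda'_\alpha,v_\alpha)$ be the orthonormal eigenpairs of $A_{N-1}$. Define the eigenfunctions $\xi_\alpha=\sqrt N\sum_jv_\alpha(j)K_{x_j}$, so that
$$R^0_{N-1}(z)=\frac1N\sum_\alpha\frac{\xi_\alpha\otimes\xi_\alpha}{\lambda'_\alpha-z}.\tag{5.4}$$
Put
$$\mathfrak c=\tfrac1{20}\min\big(\tfrac1{12},\tfrac1{3\ell}\big),\qquad\mathcal I=\{\alpha:|\lambda_\alpha'-E|\le N^{\mathfrak c}\eta_E\},\qquad\omega(B)=\sum_k\frac{a_k^2}{|1+t_km_E|^2}\,\frac{\operatorname{Tr}\Pi_kB}{n_k}.$$
By Theorem 1 and interlacing, $|\mathcal I|\prec N^{3\mathfrak c/2}$. We have $\omega(1)=|m_E|^{-2}$. In the bulk this is the equation $\operatorname{Im}Z(m_E)=0$, and at the edge it is $Z'(m_*)=0$.

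Let $t=N^{-10\mathfrak c}$, $P=P_t\Pi_\perp$ and $\hat\xi_\alpha=P\xi_\alpha$. Write $\hat\xi=(\hat\xi_\alpha)_{\alpha\in\mathcal I}$.

**Proposition 8.** *Let $h=1$ or, at the edge, $h=h_{m_*}$. For $\alpha\in\mathcal I$ and a fresh point $x$, we have $|\xi_\alpha(x)|+|\hat\xi_\alpha(x)|\prec1$. There are functions $\Gamma_{\alpha\beta}$ such that, for every smooth $\Phi$,*
$$\int(h\hat\xi_\alpha)\,\Phi(\hat\xi)\,d\sigma=\sum_{\beta\in\mathcal I}\int\Gamma_{\alpha\beta}\,\partial_\beta\Phi(\hat\xi)\,d\sigma,\tag{5.5}$$
*and*
$$\mathbb E\sum_{\alpha\in\mathcal I}\|\xi_\alpha-\hat\xi_\alpha\|_2^2+\mathbb E\sum_{\alpha,\beta\in\mathcal I}\|\Gamma_{\alpha\beta}-\omega(h)\delta_{\alpha\beta}\|_2^2\le N^{-2\mathfrak c}.\tag{5.6}$$

*Proof.* Lemma 5 at $z=E+i$, together with (5.4), gives $\|\xi_\alpha\|_2\prec1$. Lemma 4 and the $L^p$ contractivity of $P_t$ then give the pointwise bounds.

*Step 1: thermalization.* Run the flow with $M=N-1$, $\zeta=E+i\eta$, $\eta=N^{\mathfrak c}\eta_E$, $\tau=\mathfrak c/2$ and $w=iN^{-\mathfrak c/4}\eta$. Then
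$$\mathfrak g_0\le CN^{-20\mathfrak c},\qquad|b_0-m_E|\le N^{-1/4},\qquad N\eta\rho\le CN^{3\mathfrak c/2}.$$
Also $S_0=Kh_{b_0}$ and $J_0=\Psi_0^{-2}S_0^*S_0$. Hence $\|J_0\|\le C/N$ and $\operatorname{Tr}J_0\le C$.

Call $B$ *admissible* if it satisfies (5.1) and
$$\sum_ka_k^2\,|\operatorname{Tr}\Pi_kB|/n_k\le C,\qquad\mathsf q_0+\mathfrak g_0\mathsf w_0\le CN^{-10\mathfrak c}.$$
Rotation-invariant operators of bounded norm are admissible, since they have $\mathsf q_0\le CN^{-1/2}$ and $\mathsf w_0\le C$. So is $B_0=\Pi_{k_1}/a_{k_1}^2$, which has $\mathsf q_0\le Cn_{k_1}^{-1/2}$ and $\mathsf w_0\le C$. We claim that every admissible $B$ satisfies
$$\mathbb E\sum_{\alpha,\beta\in\mathcal I}|\langle\xi_\alpha,B\xi_\beta\rangle-\omega(B)\delta_{\alpha\beta}|^2\prec N^{-17\mathfrak c}.\tag{5.7}$$

We have $\omega(B_0)=1+O(1/N)$. By Lemma 4, w.o.p. $\langle\xi_\alpha,B_0\xi_\beta\rangle=\delta_{\alpha\beta}+O(1/N)$. It therefore suffices to bound the matrix elements of $B'=B-\omega(B)B_0$. For this operator,
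$$N\langle W_0^\pm\rangle=\sum_k\frac{a_k^2}{(1+t_kb_0)^\pm(1+t_kb_0)}\frac{\operatorname{Tr}\Pi_kB'}{n_k}.$$
Replacing $b_0$ by $m_E$, which is real at the edge, gives $\mathsf b\le CN^{-1/4}$. Proposition 7 then yields $\mathsf q_M\prec N^{-10\mathfrak c}$.

By Lemma 5, w.o.p. $N|w|\,\|S_M^0(z_w)\|\le1$. Write $\varphi=\varphi'+NwS_M^w\varphi$ and use (2.5). This gives $\operatorname{Im}R_M^0\le2\operatorname{Im}R_M^w$. By (5.4),
$$\sum_{\alpha\in\mathcal I}\xi_\alpha\otimes\xi_\alpha\le CN\eta\rho\,J_M .$$
The map $J\mapsto\operatorname{Tr}(JB'JB'^T)$ is monotone on positive operators. This proves (5.7).

*Step 2: smoothing.* Mollify $f$ at scale $\sqrt t$. The result $f_1$ satisfies $\|f-f_1\|_2^2\le Ct^{1/2}$ and $\|f_1'\|_2^2\le Ct^{-1/2}$. Since $\|(1-P_t)\varphi\|_2^2\le t\|\nabla\varphi\|_2^2$, it follows that $N\|(1-P_t)K_y\|_2^2\le Ct^{1/2}$.

The $k=0$ weight in $\omega$ is at most $\|Th_{m_E}\|^2/N$. Hence $\omega((1-P)^2)\le CN^{-5\mathfrak c}$. By Cauchy–Schwarz, also
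$$|\omega(P^2h)-\omega(h)|^2\le CN^{-5\mathfrak c}.$$
Applying (5.7) to $B=(1-P)^2$ bounds the first sum in (5.6) by $N^{-3\mathfrak c}$.

*Step 3: the Stein kernel.* For a fixed point $x$, define the finite-rank operator $B_x$ by
$$\langle\varphi,B_x\chi\rangle=\nabla(\mathcal L^{-1}Ph\varphi)(x)\cdot\nabla(P\chi)(x).$$
Put $\Gamma_{\alpha\beta}(x)=\langle\xi_\alpha,B_x\xi_\beta\rangle$. Integration by parts on the sphere gives (5.5), and also $\int B_x\,d\sigma(x)=P^2h$. By rotation invariance, $\operatorname{Tr}\Pi_kB_x=\operatorname{Tr}\Pi_kP^2h$. So $\omega(B_x)=\omega(P^2h)$.

We check that $B_x$ is admissible. By (T4) and $\mathcal L^{-1}\Pi_\perp=\int_0^\infty P_u\Pi_\perp\,du$,
$$\|\nabla P\varphi\|_p+\|\nabla\mathcal L^{-1}P\varphi\|_p\le Ct^{-1/2}\|\varphi\|_p,\qquad2\le p\le\infty .$$
Since $h_{m_*}=1-m_*Th_{m_*}$, the operator $h$ is polynomially bounded on $L^\infty$. This gives (5.1).

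The same formula for $h_{m_*}$ and Lemma 4 give $\|S_{0,y}\|_4+\|hS_{0,y}\|_4\le CN^{-1/2}$. The norm $\|W_0^\pm\|_2$ does not depend on $x$. Averaging its square over $x$ and using Hölder's inequality gives $\mathsf w_0\le C/t$.

Finally, write $B_x=\sum_{a=1}^{d-1}p_a\otimes p_a'$ using an orthonormal tangent frame at $x$. Then
$$\mathsf q_0^2=\sum_{a,b}\langle p_a,J_0p_b\rangle\langle p'_a,J_0p'_b\rangle .$$
Both Gram matrices are scalar, by invariance under the stabilizer of $x$. Their traces are $\operatorname{Tr}(J_0\mathcal L^{-1}P^2h^2)\le C$ and $\operatorname{Tr}(J_0\mathcal LP^2)\le C/t$. Hence $\mathsf q_0^2\le C/(td)$.

So $B_x$ is admissible. Integrate (5.7) over $x$ and use Step 2. This bounds the second sum in (5.6) by $N^{-3\mathfrak c}$. ∎

## 6. Proof of Theorem 2

Write $m=m_E$. Regard $g$ and $s$ as functions of $u=N(z-E)$, and let $e_\alpha=N(\lambda'_\alpha-E)$. Let $u,v,v_1,\dots,v_p$ range over a compact subset of $\mathbb C\setminus\mathbb R$. By Theorem 1, $g,s\prec1$. All eigenfunctions are evaluated at $x=x_N$.

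**Localization.** Let $L=N^{\mathfrak b}$, where $\mathfrak b>0$ is small in terms of $p$ and $\mathfrak c$. Put
$$\mathcal I_L=\{\alpha:|e_\alpha|\le L^2\},\qquad\phi_\alpha(u)=\frac1{e_\alpha-u}-\operatorname{Re}\frac1{e_\alpha-iL}.$$
Outside $\mathcal I_L$ we have $|\phi_\alpha|\le CL^{-2}\operatorname{Im}(e_\alpha-iL^2)^{-1}$. Apply the local law at $iL$ and at $iL^2$, together with (4.3) and (5.4). This gives
$$-\frac1{g(u)}=-\operatorname{Re}\frac1m+\sum_{\mathcal I_L}\xi_\alpha^2\phi_\alpha(u)+O_\prec(L^{-1/2}),$$
$$s(u)=\operatorname{Re}m+\sum_{\mathcal I_L}\phi_\alpha(u)+\partial_u\log g(u)+O_\prec(L^{-1/2}).$$

Accordingly, define smooth functions of $\hat\xi$ by
$$-\frac1{\hat g(u)}=-\operatorname{Re}\frac1m+\frac{i\operatorname{sgn}\operatorname{Im}u}L+\sum_{\mathcal I_L}\hat\xi_\alpha^2\phi_\alpha(u),\qquad\hat s(u)=\operatorname{Re}m+\sum_{\mathcal I_L}\phi_\alpha(u)+\partial_u\log\hat g(u).\tag{6.1}$$
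We have $|\hat g|\le L$. So $\hat g$, $\hat s$ and their derivatives in $\hat\xi$ are $O_\prec(L^C)$.

By (5.6), the event $\Omega=\{\max_{\alpha\in\mathcal I}|\xi_\alpha-\hat\xi_\alpha|\le N^{-\mathfrak c/2}\}$ has probability at least $1-N^{-\mathfrak c}$. Its complement contributes $o(1)$ to every expectation below. On $\Omega$, the differences $\hat g-g$ and $\hat s-s$, and their derivatives in $u$, are $O_\prec(L^{-1/2})$.

**Integration by parts.** Let $\mathcal D=\sum_{\mathcal I_L}\phi_\alpha(u)\hat\xi_\alpha\partial_\alpha$ and $\hat F=\prod_j\hat s(v_j)$. Apply (5.5) with $h=1$ and $\Phi=\hat\xi_\alpha\hat g(u)\hat F$. By (5.6),
$$\mathbb E\Big[\hat F\hat g(u)\sum_{\mathcal I_L}\hat\xi_\alpha^2\phi_\alpha(u)\Big]=|m|^{-2}\,\mathbb E\Big[\hat F\hat g(u)\sum_{\mathcal I_L}\phi_\alpha(u)+\mathcal D\big(\hat F\hat g(u)\big)\Big]+o(1).\tag{6.2}$$

The local law gives $\sum_\alpha|e_\alpha-u|^{-2}\prec1$ and $\sum_\alpha|e_\alpha-iL|^{-2}\prec L^{-1}$. By Cauchy–Schwarz, we may replace $\phi_\alpha(u)\phi_\alpha(v)$ in a sum by $(e_\alpha-u)^{-1}(e_\alpha-v)^{-1}$, at cost $O_\prec(L^{-1/2})$. Hence, on $\Omega$,
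$$\hat g(u)\,\mathcal D\log\hat g(v)=2\hat g(u)\hat g(v)\sum_{\mathcal I_L}\hat\xi_\alpha^2\phi_\alpha(u)\phi_\alpha(v)=2g[u,v]+O_\prec(L^{-1/2}).$$
Up to the same error, it follows that
$$\mathcal D\hat g(u)=2g'(u),\qquad\hat g(u)\,\mathcal D\hat s(v)=2\partial_vg[u,v].$$
By (6.1), again up to the same error,
$$\hat g\sum_{\mathcal I_L}\hat\xi_\alpha^2\phi_\alpha=-1+g\operatorname{Re}\frac1m,\qquad\hat g\sum_{\mathcal I_L}\phi_\alpha=g(s-\operatorname{Re}m)-g' .$$

Insert these into (6.2) and multiply by $|m|^2$. With $F=\prod_j s(v_j)$,
$$\mathbb E\Big[F\big(|m|^2-2g\operatorname{Re}m+gs+g'\big)(u)+2\sum_jF_j\,\partial_{v_j}g[u,v_j]\Big]=o(1).$$

**Symmetrization.** This expression is affine in $g=G_{NN}$, and its coefficients are symmetric in the points. We may therefore replace $g$ by $s$:
$$\mathbb E\Big[F\big((s-\operatorname{Re}m)^2+(\operatorname{Im}m)^2+s'\big)(u)+2\sum_jF_j\,\partial_{v_j}s[u,v_j]\Big]=o(1).$$
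By linearity, the same holds with $s(v_j)-\operatorname{Re}m$ as the factors of $F$. This is (2.1), with $\mathsf V=1$, for
$$\mathsf s(u)=\frac{s(u/\operatorname{Im}m)-\operatorname{Re}m}{\operatorname{Im}m}.$$
Theorem 2 follows from (T1). ∎

## 7. Proof of Theorem 3(a)

Put $\nu=N^{-1/3}$, and regard all quantities as functions of $u$, where $z=E_*+\vartheta\nu^2u$. Let
$$e_\alpha=\frac{\lambda_\alpha'-E_*}{\vartheta\nu^2},\qquad\mathsf s=\frac\vartheta\nu(s-m_*),\qquad h=h_{m_*}.$$
Then $\mathsf s$ has the form required in (T1). By (5.4) and (4.3),
$$R(u)=\frac\nu\vartheta\sum_\alpha\frac{\xi_\alpha\otimes\xi_\alpha}{e_\alpha-u},\qquad\mathsf s(u)=\text{const}+\sum_\alpha\frac1{e_\alpha-u}+\partial_u\log g(u).\tag{7.1}$$

Let all spectral parameters satisfy $|u|\le N^{\mathfrak a}$ and $|\operatorname{Im}u|\ge N^{-\mathfrak a}$. Let $L=N^{\mathfrak b}$, where $\mathfrak a\ll\mathfrak b\ll\mathfrak c$ depend on the number of factors in $F=\prod_j\mathsf s(v_j)$. We write $O_{\mathfrak a}(Y)$ for $O_\prec(N^{C\mathfrak a}Y)$.

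**Step 1: a priori bounds.** Let $y$ be a small positive power of $N$. Let
$$X=\nu\sum_\alpha\phi_\alpha\,\xi_\alpha\otimes\xi_\alpha,\qquad|\phi_\alpha|\le\operatorname{Im}(e_\alpha-iy)^{-1}.$$
The local law gives $\operatorname{Im}R(x,x;iy)+\operatorname{Tr}\operatorname{Im}R(iy)\prec\nu\sqrt y$. By Cauchy–Schwarz, for $b$ near $m_*$,
$$\|X_x\|_2+\|X\|_{HS}+\|\operatorname{dg}X\|_2+\|\operatorname{dg}(h_bX)\|_2\prec\nu\sqrt y.\tag{7.2}$$

Apply this to $N^{-C\mathfrak a}(R(u)-R(iN^{\mathfrak a}))$, and use (4.1) at $iN^{\mathfrak a}$. We find that $\|S_x\|_2$ and $\|\theta^*\|_2$ are $O_{\mathfrak a}(\nu)$. By Theorem 1, so are $g-m_*$, $s-m_*$ and $\theta_1(x)$.

**Step 2: expanding (4.2).** A superscript $\circ$ denotes a quantity independent of $x$. From $g=-1/(z+\operatorname{Tr}R+\theta_1)$ and (7.1),
$$g=g^\circ+m_*^2\theta_1+O_{\mathfrak a}(\nu^2),\qquad\mathsf s(v)=\mathsf s^\circ(v)+m_*\partial_v\theta_1(v)+O_{\mathfrak a}(\nu^2),\qquad s=s^\circ+O_{\mathfrak a}(\nu^2).$$
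In $L^2(\sigma)$ we therefore have $\theta_{h_s}=\theta_{h_{s^\circ}}+O_{\mathfrak a}(\nu^3)$ and $\theta_{h_{s^\circ}}=\theta_h+O_{\mathfrak a}(\nu^2)$. Moreover $\mathbb E_x\theta_{h_{s^\circ}}=0$.

Taylor expansion gives $\mathcal P(s)=m_*\vartheta\nu^2(u-\mathsf s^2)+O_{\mathfrak a}(\nu^3)$. Put $\mathcal C(u,v)=\langle\theta_h(u),\theta_1(v)\rangle$. Then (4.2) becomes
$$m_*\vartheta\nu^2\,\mathbb E[F(u-\mathsf s^2)]=-m_*^2\,\mathbb E\Big[F\big(\mathcal C(u,u)-\operatorname{Tr}ShS\big)+\sum_jF_j\,\partial_{v_j}\mathcal C(u,v_j)\Big]+O_{\mathfrak a}(\nu^3).\tag{7.3}$$

**Step 3: the covariances.** Put
$$\phi_\alpha(u)=\frac1{e_\alpha-u}-\frac1{e_\alpha-iL},\qquad\mathcal I_L=\{\alpha:|e_\alpha|\le L^3\}.$$
Decompose $R(u)=R(iL)+\frac\nu\vartheta\sum_\alpha\phi_\alpha(u)\,\xi_\alpha\otimes\xi_\alpha$.

At $iL$, the bound (4.1) is of order $\nu L^{-1/4}$. Outside $\mathcal I_L$ we have $|\phi_\alpha|\le CL^{-2}\operatorname{Im}(e_\alpha-iL^3)^{-1}$, so by (7.2) these terms contribute $O_\prec(\nu L^{-1/2})$. Up to errors $O_\prec(\nu L^{-1/4})$, in $L^2$ and in Hilbert–Schmidt norm respectively,
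$$\theta_h(u)=\frac\nu\vartheta\sum_{\mathcal I_L}\phi_\alpha(u)\,\Pi_\perp(\xi_\alpha\cdot h\xi_\alpha),\qquad S(u)=-\frac\nu\vartheta\sum_{\mathcal I_L}\phi_\alpha(u)\,\xi_\alpha\otimes\xi_\alpha .$$
The first formula also holds with $1$ in place of $h$.

Use Proposition 8 with $\Phi=\hat\xi_\beta$ and with $\Phi=\hat\xi_\alpha\hat\xi_\beta^2$. Up to errors of expected size $O_\prec(N^{-\mathfrak c})$,
$$\langle\xi_\alpha,\xi_\beta\rangle=\omega(1)\delta_{\alpha\beta},\qquad\langle\xi_\alpha,h\xi_\beta\rangle=\omega(h)\delta_{\alpha\beta},\qquad\operatorname{Cov}_\sigma(\xi_\alpha\cdot h\xi_\alpha,\ \xi_\beta^2)=2\omega(1)\omega(h)\delta_{\alpha\beta}.$$

Since $\sum_\alpha|e_\alpha-iL|^{-2}\prec L^{-1/2}$, (7.1) and Cauchy–Schwarz give
$$\sum_{\mathcal I_L}\phi_\alpha(u)\phi_\alpha(v)=\mathsf s[u,v]+O_{\mathfrak a}(L^{-1/4}).$$
Up to errors of expected size $O_{\mathfrak a}(\nu^2L^{-1/4})$, we obtain
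$$\mathcal C(u,v)=2\omega(1)\omega(h)\frac{\nu^2}{\vartheta^2}\,\mathsf s[u,v],\qquad\operatorname{Tr}ShS=\omega(1)\omega(h)\frac{\nu^2}{\vartheta^2}\,\mathsf s'(u).$$
By Cauchy's estimate, the first identity may be differentiated in $v$.

We now identify the constants. We have $\omega(1)=m_*^{-2}$, and
$$m_*\vartheta^3=\tfrac12m_*Z''(m_*)=-m_*^{-2}+\sum_k\frac{a_k^2\,t_km_*}{(1+t_km_*)^3}=-m_*^{-2}+\omega(1)-\omega(h)=-\omega(h).$$
Substituting into (7.3) and dividing by $m_*\vartheta\nu^2$ gives
$$\mathbb E\Big[F\big(\mathsf s'(u)+\mathsf s(u)^2-u\big)+2\sum_jF_j\,\partial_{v_j}\mathsf s[u,v_j]\Big]=O(N^{C\mathfrak a}L^{-1/5}).\tag{7.4}$$
By (T1), the rescaled eigenvalues converge vaguely to $\mathrm{Airy}_1$.

**Step 4: no points escape to the right.** We use the loop equation itself, in the manner of [BMP]. Let $u=k+i$, with $k$ an integer and $C_0\le k\le N^{\mathfrak a}/2$. Put $\mathcal Q=\mathsf s(u)^2-u$.

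Since $\min_\pm|\mathsf s\pm\sqrt u|\le|\mathcal Q|/\sqrt k$,
$$\operatorname{Im}\mathsf s\le\frac{1+|\mathcal Q|}{\sqrt k},\qquad|\mathsf s|\le2\sqrt k+\frac{|\mathcal Q|}{\sqrt k}.$$
Because $\operatorname{Im}u=1$, both $|\mathsf s'(u)|$ and $|\partial_v\mathsf s[u,v]|$ are at most $\operatorname{Im}\mathsf s(u)$, for $v\in\{u,\bar u\}$.

By linearity, apply (7.4) to $F=\mathcal Q\overline{\mathcal Q}^2$. For small $\mathfrak a$ the error is at most 1, so
$$\mathbb E|\mathcal Q|^4\le1+C\,\mathbb E\big[(|\mathcal Q|^3+|\mathcal Q|^2|\mathsf s|)\operatorname{Im}\mathsf s\big]\le C\,\mathbb E(1+|\mathcal Q|)^3+Ck^{-1/2}\,\mathbb E|\mathcal Q|^4 .$$
For large $C_0$ this gives $\mathbb E|\mathcal Q|^4\le C$, and hence $\mathbb E(\operatorname{Im}\mathsf s(k+i))^4\le Ck^{-2}$.

A rescaled eigenvalue in $[k,k+1]$ forces $\operatorname{Im}\mathsf s(k+i)\ge1/2$. So the probability of a point in $[k,N^{\mathfrak a}/2]$ is at most $C/k$. Theorem 1 excludes all larger points that come from eigenvalues below $E_0+\delta_0$.

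The largest point is thus tight from above. Together with vague convergence, this gives the joint convergence of the top points. ∎
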